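# Non-Smooth Sub-Riemannian Geodesics are Generic in Rank Two: A Construction via Sequential Convex Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sub-Riemannian length minimizers need not be smooth, but they are smooth for generic structures of rank at least three. We settle the generic regularity problem in the remaining case, rank two. In dimension three, generic structures have only smooth minimizers. In every dimension $n\ge4$, an open set of distributions has, for every metric, a minimizer that is not $C^2$. For $n\ge8$ this behavior is generic, and such minimizers start from almost every point. Both thresholds are sharp. For $n\ge14$, almost every point of a generic distribution is an interior point at which minimizers lose $C^2$ regularity and branch. The curves are obtained as limits of a sequential convex programming scheme, and the limit of the multipliers certifies their global optimality.

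## I. Introduction

Shortest paths under nonholonomic constraints are the basic objects of sub-Riemannian geometry and the simplest models of optimal motion planning. Whether they are always smooth was a central question for decades [2], until a polynomial counterexample appeared in 2025 [3]. That example leaves room for a *generic* regularity theorem, and in rank at least three such a theorem holds [4], [5]. Rank two, the case of systems with two inputs, has to our knowledge remained open. An answer should decide three points:

1. *Stability:* Can non-smooth minimizers always be removed by a small perturbation of the distribution or of the metric?
2. *Typicality:* If not, do they occur only for some distributions and at special points, or almost everywhere?
3. *Thresholds:* In which dimensions does each behavior begin?

*Related work:* Non-smoothness can only come from abnormal minimizers, discovered by Montgomery [6]. Liu and Sussmann [7] proved that regular abnormal extremals in rank two are locally minimizing for every metric. Those curves are smooth. Our minimality proof extends their comparison between excess length and a quadratic functional to points where the functional degenerates.

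On the positive side, minimizers have no corners [8], and they are $C^1$ in rank two and step at most four [9]. Abnormal curves of generic plane fields in dimension three are described in [10]. Chitour, Jean and Trélat [5] showed that an open dense set of structures of rank at least three has no abnormal minimizers, which fails in rank two by [7].

On the negative side, the minimizer of [3] is $C^2$ but not $C^3$ at an endpoint, and $C^2$ regularity cannot be lost within a natural family containing that example [11]. Interior singularities and branching were obtained in real-analytic examples in [12]. See also [13] on Carnot geodesics with Hölder controls. These works concern particular structures, and we know of no earlier non-smooth minimizer proved to survive perturbation.

Our existence step takes its form from trajectory optimization. In their analysis of GuSTO, Bonalli, Cauligi, Bylard and Pavone [1] solve convexified problems inside a trust region and pass to the limit in the adjoint vectors together with the trajectories. The result is a Pontryagin extremal of the nonlinear problem. We cast a contraction argument in this form, with a trust region that shrinks to a point at the singularity. Our subproblems degenerate there, so we prove convergence directly. The update also belongs to the family of successive approximation methods [14].

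*Statement of Contributions:* First, we give Lie bracket conditions at a single point that produce, for every metric, minimizers of class exactly $C^{1,1/2}$. Second, we show that these conditions are stable from dimension four on and generic from dimension eight on. Third, we prove that both thresholds are sharp. Together with [5], this shows that smoothness of all minimizers is generic if and only if the rank is at least three or the dimension is three.

## II. Problem Formulation and Convexification

### A. Minimizers and Bracket Conditions

Let $M$ be a smooth manifold of dimension $n\ge3$, let $\mathcal D\subset TM$ be a smooth distribution of rank two, and let $g$ be a smooth metric on $\mathcal D$. A *minimizer* is a Lipschitz curve tangent to $\mathcal D$ that is shortest among all such curves with the same endpoints. Its regularity refers to the arclength parametrization. A property is *generic* if it holds on an open dense set of distributions in the Whitney $C^\infty$ topology. We do not need $\mathcal D$ to be bracket generating. That property is generic and may be added to every statement.

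Fix $q\in M$, a line $\ell\subset\mathcal D_q$, and a local frame $(X,Y)$ of $\mathcal D$ with $X(q)\in\ell$. Put $K=[Y,X]$, and consider the brackets

$$X,\quad Y,\quad K,\quad [X,K],\quad [Y,K],\quad [X,[X,K]],\quad [X,[Y,K]],\tag{1}$$

$$[Y,[Y,K]],\qquad [X,[X,[X,K]]].\tag{2}$$

We use the following assumptions:

- $(A_1)$ The vectors $X,Y,K$ are independent at $q$.
- $(A_2)$ Some covector $\lambda\in T_q^*M$ annihilates the seven vectors (1) and neither of the two vectors (2).
- $(A_3)$ The brackets of length at most five span a space of dimension $14$ at $q$, which is the largest possible value.

Assumption $(A_3)$ implies $(A_1)$. In Appendix A we check that $(A_2)$ depends only on $\mathcal D$ and $\ell$. We call $(A_1)$ with $(A_2)$ the *endpoint case*, and $(A_3)$ the *interior case*.

### B. Normal Form and Convex Subproblems

Consider variables $t,x,y\in\mathbb R$ and $r,p\in\mathbb R^{n-3}$, and a fixed vector $p_0$. Give $(t,y,x,r,p-p_0)$ the weights $(1,\nu,\nu+1,\nu+2,\nu+2)$, where $\nu=3/2$ in the endpoint case and $\nu=1$ in the interior case. A function has *order* $k$ if it is a finite sum of smooth multiples of monomials of weight at least $k$. Differentiation in a variable lowers the order by at most the weight of that variable.

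**Lemma II.1.** *In either case, after multiplying $g$ by a constant, there are coordinates $(t,x,y,r)$ centered at $q$ in which $\ell=\mathbb R\partial_t$, $g_q=dt^2+dy^2$, and $\mathcal D$ is spanned by*

$$X=\partial_t+y\partial_x+a\cdot\partial_r,\qquad Y=\partial_y,\qquad a=x\,a_1(t,x,r)+y^2a_2(t,x,y,r).\tag{3}$$

*Moreover, for some $p_0$, the function $H=p\cdot a$ equals $H_0+R$, where $R$ has order $5$ and*

$$H_0=\tfrac13y^3+3t^2x\quad\text{(endpoint case)},\qquad H_0=\tfrac12(x^2+ct^2y^2),\ \ c=\tfrac4{35}\quad\text{(interior case)}.$$

We regard $t$ as time and $y$ as a control. Given a control, the state and the adjoint $(\xi,p)$ are defined by

$$\dot x=y,\quad \dot r=a,\quad \dot\xi=-H_x,\quad \dot p=-H_r,\qquad (x,r,\xi,p)(0)=(0,0,0,p_0).\tag{4}$$

A solution is an abnormal extremal if $\xi+H_y\equiv0$.

Write $t_+=\max\{t,0\}$ and $y_0(t)=\varepsilon t_+^{3/2}$. In the endpoint case we take $\varepsilon=1$ and $t\in[0,\tau_0]$. In the interior case we take $|\varepsilon|\le1$ and $t\in[-\tau_0,\tau_0]$. The trust region is

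$$|y-y_0(t)|\le C_1t^2.\tag{5}$$

Let $y_k$ satisfy (5), and let $(x_k,r_k,\xi_k,p_k)$ solve (4). Linearize the dynamics in $(x,r)$ along this solution, and minimize the terminal value of $\xi_kx+p_k\cdot r$ from the same initial state. By the adjoint equations this amounts to

$$(\mathbf P)_{k+1}:\qquad \text{minimize }\int\big(\xi_ky+H(t,x_k,y,r_k,p_k)\big)\,dt\quad\text{subject to (5)}.$$

We will see that the integrand is strictly convex in $y$ on the trust region for $t\ne0$.

## III. Non-Smooth Minimizers: Construction and Theoretical Analysis

### A. The Scheme

**Algorithm 1.** Start from $y_0$, with $C_1$ large and then $\tau_0$ small. For $k=0,1,2,\dots$:

1. Integrate (4) with the control $y_k$.
2. Let $y_{k+1}$ be the solution of $(\mathbf P)_{k+1}$.

**Remark III.1.** Unlike in [1], the adjoint is prescribed at the singular point, and the subproblems do not involve the length. The scheme finds a curve that is extremal for the constraints alone. That this curve is shortest requires a separate argument.

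### B. Minimality Guarantees

Call a curve *exactly $C^{1,1/2}$ at $q$* if it is $C^{1,1/2}$, is smooth away from $q$, and is not $C^{1,\alpha}$ near $q$ for any $\alpha>1/2$.

**Theorem III.1.** *Let $g$ be any smooth metric on $\mathcal D$. In both cases Algorithm 1 converges, together with its adjoint vectors, and its limits have the following properties.*

1. *Under $(A_1)$ and $(A_2)$, there is a curve starting at $q$, tangent to $\ell$, which is the unique minimizer between its endpoints and is exactly $C^{1,1/2}$ at $q$.*
2. *Under $(A_3)$, there are curves $\gamma_\varepsilon$, $|\varepsilon|\le1$, having $q$ as an interior point and tangent to $\ell$ there, each of which is the unique minimizer between its endpoints. They coincide up to $q$ and are pairwise distinct immediately after $q$. For $\varepsilon\ne0$, the curve $\gamma_\varepsilon$ is exactly $C^{1,1/2}$ at $q$.*

The proof is in Appendix A. For the converse direction, take a local frame $(X_1,X_2)$. For a covector $\lambda$, define the matrix
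$$S_{ij}(\lambda)=\langle\lambda,[X_i,[X_j,[X_1,X_2]]]\rangle,$$
which is symmetric by the Jacobi identity. Consider the following frame-independent assumption:

- $(A_4)$ The matrix $S(\lambda)$ is invertible for every nonzero $\lambda\in T^*M$ that annihilates all brackets of length at most three.

**Proposition III.1.** *Under $(A_4)$, all minimizers are smooth, for every metric.*

This is proved in Appendix B.

### C. Generic Distributions

**Corollary III.1.** *Suppose that $M$ carries a distribution of rank two. In each item, the conclusion holds for every smooth metric on the distribution.*

1. *If $n=3$, all minimizers of a generic distribution are smooth.*
2. *If $n\ge4$, every distribution in some nonempty open set has a minimizer that is not $C^2$.*
3. *If $n\ge8$, then for a generic distribution, Theorem III.1(1) applies at every $q$ outside a closed null set and for all but finitely many lines $\ell\subset\mathcal D_q$.*
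4. *If $n\ge14$, then for a generic distribution, Theorem III.1(2) applies at every $q$ outside a closed null set and for every line $\ell\subset\mathcal D_q$.*
5. *If $M=\mathbb R^n$ with $n\le7$, every distribution in some nonempty open set has only smooth minimizers.*

*Proof.* We use jet transversality in the following form [15]. Let $\Sigma$ be a closed, diffeomorphism-invariant, semialgebraic set of jets of distributions, of codimension $d\ge1$. For a generic distribution, the points whose jet lies in $\Sigma$ form a closed null set, which is empty if $d>n$.

1) Locally take $X_1=\partial_t+f_1\partial_z$ and $X_2=\partial_y+f_2\partial_z$, so that $[X_1,X_2]=m\partial_z$. Assumption $(A_4)$ fails exactly where
$$m=X_1m=X_2m=0,\qquad \det(X_iX_jm)=0.$$
After a linear change of coordinates, $f_1=f_2=0$ at the point. The six numbers $m$, $X_im$ and $X_iX_jm$ with $i\le j$ then depend triangularly on $\partial_tf_2$ and its derivatives of order at most two in $(t,y)$. Hence they define a submersion on jets, and failure has codimension four. Apply Proposition III.1.

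2) Section IV-A gives a germ for which $(A_1)$ and $(A_2)$ persist, at a nearby point, under $C^4$-small perturbations. Any distribution is locally a graph over a coordinate plane, so this germ can be inserted into it with a cutoff function.

3) Call $\ell$ *good* if the vectors (1), together with either one of the vectors (2), are independent. For a good line, a generic covector annihilating (1) satisfies $(A_2)$. For the frame $(X+\kappa Y,Y)$, goodness is the nonvanishing of a polynomial in $\kappa$ and the $4$-jet. If one line is good, therefore, all but finitely many are. The jets with no good line form an algebraic set, which is proper by Section IV-B.

4) The failure of $(A_3)$ is an algebraic condition. It is proper, as shown by the product of $\mathbb R^{n-14}$ with the free nilpotent group of rank two and step five.

5) Assumption $(A_4)$ is open, and Section IV-C gives examples satisfying it. ∎

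Item 1 shows that the threshold in item 2 is sharp, and item 5 does the same for item 3.

## IV. Examples and Discussion

For a system of the form (3), direct computation gives, at the origin,

$$\operatorname{ad}_X^{j+1}K=-\partial_t^ja_1\cdot\partial_r,\qquad \operatorname{ad}_X^j[Y,K]=2\,\partial_t^ja_2\cdot\partial_r,\qquad [Y,[Y,K]]=6\,\partial_ya_2\cdot\partial_r.\tag{6}$$

### A. A Stable Germ in Dimension Four and Higher

Take $a=(\tfrac13y^3+3t^2x+\tfrac12x^2,0,\dots,0)$ and $\lambda=p_t\,dt+p_x\,dx+p_y\,dy+dr_1$, and restrict to $r=0$. For the frame $(X+\kappa Y,Y)$, the pairings of $\lambda$ with (1) are

$$p_t+yp_x+\kappa p_y+a^1,\quad p_y,\quad p_x+y^2,\quad 2\kappa y-3t^2-x,\quad 2y,\quad 2\kappa^2-6t-y,\quad 2\kappa,$$

where $a^1$ is the first component of $a$. These seven functions of $(t,x,y,\kappa,p_t,p_x,p_y)$ vanish at the origin and have invertible differential there. The pairings with (2) equal $2$ and $-6$ at the origin. A $C^4$-small perturbation of the frame changes the seven functions little in $C^1$, so their common zero persists. The two inequalities and $(A_1)$ persist as well.

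### B. A Good Line in Dimension Eight and Higher

Take $a=(x,\ y^2,\ tx,\ ty^2,\ \tfrac13y^3+3t^2x,\ 0,\dots,0)$. By (6), the vectors (1) span $\partial_t,\partial_x,\partial_y,\partial_{r_1},\dots,\partial_{r_4}$. Both vectors (2) are nonzero multiples of $\partial_{r_5}$.

### C. Nilpotent Groups

For $n=3,4,5$, the Heisenberg, Engel and Cartan groups have step at most three, so $(A_4)$ holds vacuously.

For $n=7$, take the quotient of the free nilpotent algebra of rank two and step four by the central element
$$[X_1,[X_1,[X_1,X_2]]]+[X_2,[X_2,[X_1,X_2]]].$$
Every matrix $S(\lambda)$ in $(A_4)$ is then nonzero, symmetric and trace-free, hence invertible. For $n=6$, take a further quotient by $[X_1,[X_2,[X_1,X_2]]]$.

In contrast, the free Carnot group of rank two and step five satisfies $(A_3)$, so it has branching minimizers with interior singularities.

## V. Conclusions

We determined for which ranks and dimensions sub-Riemannian minimizers are generically smooth. In rank two, non-smooth minimizers are stable from dimension four on and typical from dimension eight on, whatever the metric.

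Two questions remain. We have not proved a lower bound on the regularity of all minimizers of a generic structure, and it is natural to ask whether $C^{1,1/2}$ is the worst case. We also do not claim that $14$ is the least dimension for generic interior singularities.

## Appendix A: Proof of Theorem III.1

### A. Proof of Lemma II.1

*Independence of the frame.* In this paragraph only, give $X$ degree $2$ and $Y$ degree $3$. The brackets (1) span those of degree at most $10$, and the brackets (2) span those of degree $11$.

For a function $f$ and a bracket $B$, give $fB$ the degree $\deg B-2\operatorname{ord}_qf$, where $\operatorname{ord}_q$ is the order of vanishing at $q$. Every bracket has degree at least $2$, so the Leibniz rule shows that degrees are subadditive under Lie brackets.

Another frame $(\tilde X,\tilde Y)$ with $\tilde X(q)\in\ell$ consists of nonzero constant multiples of $X$ and $Y$ plus terms of lower degree. Hence, at $q$, each of its brackets is a nonzero multiple of the same bracket of $(X,Y)$ plus brackets of lower degree. Thus $(A_2)$ is unchanged.

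*Coordinates.* Take $(X,Y)$ orthonormal. By $(A_1)$ there are independent first integrals $t,x,r$ of $Y$, vanishing at $q$, such that $Xt=Kx=1$ and $Xx=Kt=0$ at $q$. Put $y=Xx/Xt$. Then $y=0$ and $Yy=Kx=1$ at $q$, so $(t,x,y,r)$ are coordinates. Replacing $(x,y)$ by $(x-\kappa t^2/2,\ y-\kappa t)$ for a suitable $\kappa$ makes $Xy=0$ at $q$.

Now $\mathcal D$ is spanned by $\partial_y$ and $\partial_t+y\partial_x+a\cdot\partial_r$, with $a=Xr/Xt$, and $g_q=dt^2+dy^2$. We change $r$ twice.

- First replace $r$ by first integrals, depending on $(t,x,r)$, of $\partial_x+a_y(t,x,0,r)\cdot\partial_r$. This gives $a_y=0$ on $\{y=0\}$.
- Then replace $r$ by first integrals, depending on $(t,r)$, of $\partial_t+a(t,0,0,r)\cdot\partial_r$. This preserves the previous property and gives $a=0$ on $\{x=y=0\}$.

We obtain (3), and from now on $X,Y$ denote the fields in (3).

*Endpoint case.* The covector in $(A_2)$ has the form $p_0\cdot dr$. By (6), the function $p_0\cdot a(t,x,y,0)$ has no terms in $x,tx,y^2,ty^2$, and has nonzero coefficients at $y^3$ and $t^2x$. All other monomials allowed in $H$ by (3) have weight at least $5$. The dilation $(t,x,y)\mapsto(\mu t,\mu^2x,\mu y)$, with $\mu\ne0$ of either sign, multiplies the ratio of the two coefficients by $\mu^{\pm1}$. Choosing $\mu$ and rescaling $p_0$ and $g$ gives the stated $H_0$.

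*Interior case.* Exactly eleven monomials of weight at most four are allowed in $a$:
$$x,\ tx,\ t^2x,\ x^2,\ y^2,\ ty^2,\ y^3,\ t^2y^2,\ ty^3,\ y^4,\ xy^2.$$
Suppose that a fixed $p$ annihilates their coefficient vectors. Then $X(p\cdot r)=p\cdot a$ has order $5$, and $Y(p\cdot r)=0$. Since $X$ and $Y$ lower the order by at most one, $p\cdot dr$ annihilates all brackets of length at most five at $q$.

By $(A_3)$, such $p$ form a space of dimension at most $n-14$ in $\mathbb R^{n-3}$. The eleven vectors are therefore independent, and $p_0$ can be chosen to give the stated $H_0$. ∎

### B. Convergence of Controls and Multipliers

Assume $C_1\tau_0^{1/2}\le1$. Every continuous control satisfying (5) then has $|y|\le2|t|^{3/2}$. By (3) and (4),
$$x=O(|t|^{5/2}),\qquad r=O(|t|^{7/2}),\qquad p-p_0=O(|t|^{7/2}),$$
with constants independent of $C_1$. In particular, a function of order $k$ is $O(|t|^k)$. In this subsection $o(1)$ refers to $\tau_0\to0$.

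Let $F(t,y)=\xi_k+H_y(t,x_k,y,r_k,p_k)$, the derivative of the integrand of $(\mathbf P)_{k+1}$. Below, $C_0$ is independent of $C_1$.

*Endpoint case.* We have $\xi_k=-t^3+O(t^{7/2})$ and $H_y=y^2+O(t^{7/2})$. Hence
$$|F(t,y_0)|\le C_0t^{7/2},\qquad F_y=(2+o(1))t^{3/2}\ \text{ on (5)}.$$

*Interior case.* The choice $c=4/35$ gives $ct^2y_0=\int_0^t\!\int_0^sy_0$. Since $R_x=O(|t|^3)$ and $R_y=O(t^4)$,
$$|F(t,y_0)|\le(C_1/12+C_0)t^4,\qquad F_y=(c+o(1))t^2\ \text{ on (5)}.$$

Note that $1/(12c)=35/48<1$. In both cases, for $C_1$ large and then $\tau_0$ small, $F(t,\cdot)$ has a unique zero $y_{k+1}(t)$ in the interior of the trust region for $t\ne0$. This zero depends continuously on $t$.

Now let two controls differ by at most $Dt^2$. Their states $x$ differ by at most $D|t|^3/3$. By Gronwall's inequality and $a_y=O(|y|)$, their variables $r$ and $p$ differ by $O(Dt^4)$. At fixed $y$, the two functions $F$ then differ by

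- $O(Dt^4)$ in the endpoint case;
- at most $Dt^4/12+O(D|t|^5)$ in the interior case, where $R_{xx}=O(|t|)$, $R_{xy}=O(t^2)$ and $R_{yr},R_{yp}=O(|t|)$.

Divide by $F_y$. The update is a contraction for the complete metric $\sup|y-\tilde y|/t^2$, with constant $o(1)$ or $35/48+o(1)$, respectively.

Thus $y_k$ converges to a limit $\sigma$, and the states and adjoints converge uniformly. The limit solves (4) and satisfies
$$\xi+H_y=0.\tag{7}$$
In the interior case its restriction to $t\le0$ does not depend on $\varepsilon$, because (4) is integrated outward from $t=0$.

*Regularity.* For $t\ne0$ we have $H_{yy}>0$, so (7) and (4) show that $\sigma$ is smooth there. Differentiating (7) gives $\dot\sigma=-A/B$, where
$$A=-H_x+H_{ty}+yH_{xy}+a\cdot H_{ry}-H_r\cdot a_y,\qquad B=H_{yy}.$$
Up to terms of orders $4-\nu$ and $5-2\nu$, the pair $(A,B)$ equals $(-3t^2,\,2y)$ in the endpoint case and $(-x+2cty,\,ct^2)$ in the interior case. Substituting $\sigma=y_0+O(t^2)$ yields
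$$\dot\sigma=\tfrac32\varepsilon t_+^{1/2}+O(|t|).\tag{8}$$

Consequently, the time derivative of a function of order $k$ is $O(|t|^{k-1})$ along the solution. Differentiating $-A/B$ gives
$$\ddot\sigma=O(|t|^{-1/2}),\qquad\text{and in the endpoint case}\quad\ddot\sigma=\tfrac34t^{-1/2}+O(1).\tag{9}$$

The curve $\gamma(t)=(t,x,\sigma,r)$ is therefore $C^{1,1/2}$, and so is its arclength parametrization. Arclength from $q$ is $s=t+O(t^2)$, so $y=\varepsilon s_+^{3/2}+O(s^2)$ along $\gamma$. This proves the regularity and branching claims. It remains to prove minimality.

### C. Comparison with a Competitor

Restrict $\gamma$ to $[0,\tau]$ in the endpoint case and to $[-\tau,\tau]$ in the interior case, and let $L$ be the length of this arc. From now on $o(1)$ refers to $\tau\to0$ with $\tau_0$ fixed. All estimates, including those written with $\lesssim$, are uniform in $\varepsilon$ and in the competitor.

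In the endpoint case, extend the solution of (4) to $t<0$ with the control $\sigma=0$. There $x=r=0$, $p=p_0$ and $\xi+H_y=O(|t|^3)$.

#### 1) Estimates common to both cases

Let $\tilde\gamma=(t,\tilde x,\tilde y,\tilde r)$ be a horizontal curve with the same endpoints and with length at most $L$. It stays within $O(\tau)$ of $q$. Parametrize it by arclength $s\in[s_-,s_+]$ so that $t(0)=0$, with $s_-=0$ in the endpoint case. Primes denote derivatives in $s$. We do not assume that $t(s)$ is monotone.

Define
$$\delta=\tilde y-\sigma(t(s)),\qquad w=(\delta_x,\delta_r)=\big(\tilde x-x(t(s)),\ \tilde r-r(t(s))\big).$$
These functions vanish at $s_\pm$, and we extend them by zero. Since $|w'|\lesssim|\delta|+|w|$,
$$|w(s)|\lesssim\int_s^{s_+}|\delta|.\tag{10}$$

Identify each plane of $\mathcal D$ with $\mathbb R^2$ through $(dt,dy)$. Let $|\cdot|_t$ be the norm given by $g$ at $\gamma(t)$, and let $\theta_t$ be the unit covector dual to the direction $(1,\dot\sigma(t))$. For the velocity $v=(t',\tilde y')$, set
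$$\rho=|v|_t-\theta_t(v)\ge0,\qquad \tfrac12b^2=\int\rho\,ds.$$
Thus $b^2\lesssim\tau$, and $|v|_t=1+O(|\delta|+|w|)$.

If $\varphi$ is the angle between $v$ and $(1,\dot\sigma)$, then $\rho=|v|_t(1-\cos\varphi)$. The derivative $\delta'=\tilde y'-\dot\sigma t'$ is a linear form in $v$, of norm $1+o(1)$, that vanishes on $(1,\dot\sigma)$. Hence $|\delta'|=(1+o(1))|\sin\varphi|$. Also $\theta_t=dt+o(1)$. Therefore
$$\int\delta'^2\le(1+o(1))b^2,\qquad t'=1-\rho+o(1),\qquad t(s)=(1+o(1))s+O(b^2).\tag{11}$$
In addition, $|t(s)|\lesssim|s|$ and $|\delta'|\le2$.

Put $P(t)=\theta_t(0,1)$. Then $P=O(|t|^{1/2})$ and $\dot P=(1+o(1))\ddot\sigma+O(1)$. We have
$$\theta_t(v)=|(1,\dot\sigma)|_t\,t'+P(t)\delta',$$
and the first term integrates to $L$. Since $s_+-s_-\le L$, using (10) we obtain the **length inequality**
$$\tfrac12b^2\le-\int P(t)\,\delta'\,ds+C\int|\delta|\,ds.\tag{12}$$

The limit multiplier provides a second relation. Let
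$$\mathcal R=H(t,\tilde x,\tilde y,\tilde r,p)-H-H_x\delta_x-H_y\delta-H_r\cdot\delta_r,$$
where $p$, $H$ and the derivatives of $H$ are evaluated along the reference solution at time $t(s)$. By (4),
$$(\xi\delta_x+p\cdot\delta_r)'=t'\big(\mathcal R+(\xi+H_y)\delta\big).$$
Integration gives the **endpoint identity**
$$\int t'\big(\mathcal R+(\xi+H_y)\delta\big)\,ds=0.\tag{13}$$

If $b=0$, then $\delta=w=0$ and $t'>0$, so $\tilde\gamma$ is $\gamma$. It suffices to exclude $b>0$ for small $\tau$.

#### 2) The endpoint case

By (11), $|\delta(s)|\le(1+o(1))b\sqrt s$. Put $N=\int s^{3/2}\delta^2ds$. We first show that
$$\int\big(s^{3/2}\delta^2+\tfrac13\delta^3\big)\,ds=o(N+b^{11/2}).\tag{14}$$

The contribution of $H_0$ to $\mathcal R$ is $\sigma\delta^2+\delta^3/3$. On the segment joining the reference point to the competitor,
$$|t|,|y|\lesssim s,\qquad |x|\lesssim s^2,\qquad |r|,|p-p_0|\lesssim s^3.$$
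Since $R_{yy}$ has order $2$, it is $O(s^2)$ there. By (3), $R_{xy}$ and $R_{yr}$ are $O(s)$. The contribution of $R$ is therefore $O(s^2\delta^2+|w|^2)$. By (10) and Hardy's inequality, $\int|w|^2\lesssim\int s^2\delta^2$, so this contribution integrates to $O(\tau^{1/2}N)$.

Let $s_0=b^{3/2}$. On $[0,s_0]$, the remaining integrands in (13) and the integrand in (14) are
$$O(b^2s^{5/2}+b^3s^{3/2}+bs^{7/2}),$$
and they contribute $o(b^{11/2})$. For $s\ge s_0$, (11) gives $t=(1+o(1))s$. Hence $\sigma=(1+o(1))s^{3/2}$ and (7) holds there.

The remaining error is at most $\int(o(1)+C\rho)(s^{3/2}\delta^2+|\delta|^3)$. To bound it, observe that
$$|\delta|^3\lesssim s^{3/2}\delta^2+b^{9/2}\mathbf 1_{\{s\le b\}},\qquad \sup s^{3/2}\delta^2\le\int\big(\tfrac32s^{1/2}\delta^2+2s^{3/2}|\delta\delta'|\big)\lesssim bN^{1/2}.$$
The error is thus $o(N+b^{11/2})+O(b^3N^{1/2}+b^{13/2})$. Since $b^3N^{1/2}\le b^{1/4}(N+b^{11/2})$, this proves (14).

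For $s\ge b$, the integrand in (14) is at least $\frac12s^{3/2}\delta^2$. For $s\le b$, both of its terms are $O(b^{9/2})$. Hence $N\lesssim b^{11/2}$.

Where $\delta\ge0$, the integrand is at least $s^{3/2}\delta^2$. Where $\delta<0$, it is at least $-b_1^2s^{3/2}(b_1/3-s)_+$, with $b_1=(1+o(1))b$. Therefore, for small $\tau$,
$$\int s^{3/2}\delta_+^2\,ds\le\Big(\tfrac4{35}\,3^{-7/2}+o(1)\Big)b^{11/2}\le\frac{b^{11/2}}{400}.$$

Split at $s=b/4$, using the pointwise bound on the first part and the Cauchy–Schwarz inequality on the second:
$$\int s^{-1/2}\delta_+\,ds\le\Big(\frac14+\frac1{20}\sqrt{\frac{16}3}+o(1)\Big)b^2\le\frac25b^2.\tag{15}$$
The same splitting, with $N\lesssim b^{11/2}$, gives $\int s^{-1/2}|\delta|\lesssim b^2$. In particular $\int|\delta|=o(b^2)$.

Finally, integrate by parts in (12) on $s\ge s_0$. The part $s\le s_0$ and the boundary term are $O(bs_0)=o(b^2)$. By (9) and (11), for $s\ge s_0$,
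$$\dot P(t)\,t'=\big(\tfrac34+o(1)+O(\rho)\big)s^{-1/2},$$
and $\int\rho s^{-1/2}|\delta|\lesssim b^3$. With (15), we conclude that
$$\tfrac12b^2\le\big(\tfrac3{10}+o(1)\big)b^2.$$
This is impossible for $b>0$ and small $\tau$.

#### 3) The interior case

Now (7) holds for all $t$. Put
$$N=\int(s^2\delta^2+\delta_x^2)\,ds,\qquad e=s^2\delta^2+\delta^4+\delta_x^2.$$
Integration by parts gives $\int\delta^4=-4\int s\delta^3\delta'\le8N^{1/2}(\int\delta^4)^{1/2}$. Hence $\int e\lesssim N$. By (3), $|\delta_r'|\lesssim e^{1/2}+|\delta_r|$, so $\sup|\delta_r|\lesssim(\tau N)^{1/2}$.

Expand $R$ at the reference point. The coefficient of a monomial of degrees $(i,j,k)$ in $(\delta,\delta_x,\delta_r)$ is $O(|s|^{(5-i-2j-3k)_+})$. All deviations are $O(\tau)$. Thus every term with $i+j+k\ge2$, and also the Taylor remainder of degree five, is
$$O\big(\tau e+|\delta_r|e^{1/2}+|\delta_r|^2\big).$$
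These terms integrate to $O(\tau N)$, and (13) becomes
$$\int t'(\delta_x^2+ct^2\delta^2)\,ds=O(\tau N).$$

By (11), $t^2\ge s^2/2-Cb^4$ and $t'=1-\rho+o(1)$. Consequently
$$N\lesssim b^4\int\delta^2+b^2\sup(s^2\delta^2+\delta_x^2).$$
We have $\int\delta^2\lesssim(\tau N)^{1/2}$, and Poincaré's inequality gives $\|\delta\|_{L^2}\lesssim\tau b$. Moreover,
$$\sup(s^2\delta^2+\delta_x^2)\lesssim\int\big(|s|\delta^2+s^2|\delta\delta'|+|\delta_x\delta|\big)\lesssim\tau bN^{1/2}.$$
Since $b\lesssim\tau^{1/2}$, it follows that
$$N^{1/2}\lesssim\tau b^3.\tag{16}$$

Let $m=\tau^{1/4}b$, so that $b^2=o(m)$. By (11), $|t|$ is comparable to $|s|$ for $|s|\ge m$. Some point of $[m/2,m]$ has $\delta^2\lesssim N/m^3$, and hence
$$\sup_{|s|\le m}|\delta|\lesssim bm^{1/2}+N^{1/2}m^{-3/2}.$$

In (12), the integral of $P\delta'$ over $|s|\le m$ is $O(bm)$. On $|s|\ge m$ we integrate by parts and use (9). Together with (16), this gives
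$$b^2\lesssim bm+m^{1/2}\sup_{|s|\le m}|\delta|+\int_{|s|\ge m}|s|^{-1/2}|\delta|\,ds\lesssim bm+\frac{N^{1/2}}m\lesssim\tau^{1/4}b^2.$$
This is again impossible for $b>0$ and small $\tau$. The proof of Theorem III.1 is complete. ∎

## Appendix B: Proof of Proposition III.1

Under $(A_4)$, no nonzero covector annihilates all brackets of length at most four. By [9], every minimizer of a rank-two structure of step at most four is $C^1$. Thus a minimizer $\gamma$ has a continuous unit control $u=(u_1,u_2)$ in a local orthonormal frame $(X_1,X_2)$.

Normal minimizers are smooth, so assume that $\gamma$ has an abnormal lift $\lambda(s)\ne0$. Put
$$h_i=\langle\lambda,X_i\rangle,\qquad z_i=\langle\lambda,[X_i,[X_1,X_2]]\rangle.$$
Differentiating $h_1=h_2=0$ gives $\langle\lambda,[X_1,X_2]\rangle=0$. Differentiating again gives $u\cdot z=0$. We also have $z'=Su$.

Where $z\ne0$, the control is $\pm(z_2,-z_1)/|z|$, with locally constant sign. The lift then follows an orbit of the smooth vector field $W=z_2\vec h_1-z_1\vec h_2$, where $\vec h_i$ is the Hamiltonian field of $h_i$. Hence $\gamma$ is smooth there.

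Suppose that $z(s_*)=0$. By $(A_4)$, $S=S(\lambda(s_*))$ is invertible, and
$$z(s)=(s-s_*)Su(s_*)+o(|s-s_*|).$$
So $s_*$ is an isolated zero of $z$, and $u(s_*)\cdot Su(s_*)=0$. It follows that $\det S<0$.

The linearization of $W$ at the equilibrium $\lambda(s_*)$ has image $\operatorname{span}(\vec h_1,\vec h_2)$, on which it acts by $u\mapsto((Su)_2,-(Su)_1)$. Its nonzero eigenvalues are therefore $\pm\sqrt{-\det S}$. They are simple, and their eigenvectors project to two distinct lines of $\mathcal D$.

Along $W$, the parameter $s$ changes at speed $|z|$, which is comparable to $|s-s_*|$. On each side of $s_*$, the orbit thus converges exponentially to $\lambda(s_*)$ in forward or backward time. It lies on the strong stable or the strong unstable manifold, and each of these is a smooth curve [16].

The two manifolds project to smooth regular curves with different tangent lines. Since $\gamma$ is $C^1$, it follows the same curve on both sides of $s_*$, or on the only side if $s_*$ is an endpoint. Hence $\gamma$ is smooth at $s_*$. ∎
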